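# Weak sublevel sets and Morse homology for harmonic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Morse homology for the Dirichlet energy, perturbed by a generic potential, on maps from a closed manifold $M$ of dimension $n\ge3$ to a closed manifold $N$. The target is only assumed to carry no stable harmonic cones up to dimension $n$. The generators are smooth solutions, and below each regular level the homology is the Čech homology of the sublevel set in its weak topology. If $\pi_1(N)$ is finite, the total homology is that of $C^0(M,B\pi_1(N))$. So, in contrast to the case of loops, the higher homotopy groups of $N$ drop out. The strong Morse inequalities follow.

## 1 Main results

Let $M$ and $N$ be closed connected Riemannian manifolds with $n=\dim M\ge3$, and embed $N\subset\mathbb R^L$ isometrically. A potential $V\in C^\infty(M\times N)$ defines the **action**
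$$\mathcal S_V(u)=\int_M\tfrac12|du|^2-V(x,u),\qquad u\in\Lambda:=W^{1,2}(M,N).$$
By a **critical point** we always mean a *smooth* solution of $\tau(u)+\nabla V(x,u)=0$, where $\tau$ is the tension field. For $V=0$ these are the harmonic maps.

For $M=S^1$, Weber [W] proved that the Morse complex of $\mathcal S_V$ computes the homology of the sublevel sets, and he pointed to higher dimensional domains as a possible sequel. For $n\ge3$ the ingredients of his proof are missing. The space $\Lambda$ is not a Hilbert manifold, the Palais–Smale condition fails, and the heat flow develops singularities.

We give the sublevel set
$$\Lambda^a=\{u\in\Lambda\mid\mathcal S_V(u)\le a\}$$
the $L^2$ topology. On $\Lambda^a$ this is the weak $W^{1,2}$ topology, and it makes $\Lambda^a$ a compact metric space. Its **Čech homology** $\check H_*(\Lambda^a)$ is the inverse limit of the singular homology of its open neighborhoods in $L^2(M,\mathbb R^L)$; see [MS]. Coefficients lie in a fixed principal ideal domain.

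### 1.1 Harmonic map Morse homology

**Definition 1.1.** The target $N$ is **$n$-regular** if the following holds for $3\le l\le n$. Every smooth harmonic map $\omega:S^{l-1}\to N$ whose cone $\omega(z/|z|)$ is stable on $\mathbb R^l\setminus\{0\}$ is constant.

This is the usual condition that makes stable stationary harmonic maps smooth in dimension $n$ [Hs]. It excludes nonconstant stable harmonic 2-spheres, because their cones are stable. It passes to Riemannian products, covers and quotients.

The round sphere $S^k$ is $n$-regular for $3\le n\le\min\{k,5\}$ [SU3, LW2]; see [Li] for the optimal range. Compact Lie groups with bi-invariant metrics are 3-regular [Kr]. So are all metrics on $S^k$, $k\ge3$, that are $C^2$-close to the round one (Lemma 2.7).

**Chain groups.** Call $V$ **Morse** if all critical points are nondegenerate. This is a generic property (Lemma 2.6). Call $a$ **regular** if no critical point has action $a$. Let $\mathrm{Crit}^a_j$ be the set of critical points of Morse index $j$ and action at most $a$. Let $\mathrm{CM}^a_j$ be the free module that it generates.

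One has to work in a bounded range of degrees. Already from $S^3$ to $S^3$ there are harmonic maps of bounded energy and unbounded index that converge to a singular map [BiC].

**Boundary operator.** Extend $V$ to $M\times\mathbb R^L$, and let $W$ be a smooth function equal to $\frac12\operatorname{dist}(\cdot,N)^2$ near $N$, as in Hypothesis 2.1. On $W^{1,2}(M,\mathbb R^L)$ consider the Ginzburg–Landau functional
$$\mathcal S_\varepsilon(u)=\int_M e_\varepsilon(u)-V(x,u),\qquad e_\varepsilon(u)=\tfrac12|du|^2+\varepsilon^{-2}W(u).$$
It reduces to a smooth proper function $f_\varepsilon$ of finitely many variables with the same critical points and indices (Lemma 3.1).

Fix $d\ge0$. Part a) of Theorem A identifies the generators of $\mathrm{CM}^a_j$, $j\le d+1$, with critical points of $f_\varepsilon$. Perturb $f_\varepsilon$ away from these points to a Morse function, and choose a Morse–Smale metric. The signed count of negative gradient lines defines $\partial:\mathrm{CM}^a_j\to\mathrm{CM}^a_{j-1}$ for $j\le d+1$. We write $\mathrm{HM}^a_j$, $j\le d$, for the homology.

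**Theorem A (Natural isomorphism).** *Let $N$ be $n$-regular, $V$ Morse, $a$ regular, and $d\ge0$.*

a) *Every set $\mathrm{Crit}^a_j$ is finite. For all small $\varepsilon$ there is an index preserving bijection $u\mapsto u_\varepsilon$ from $\mathrm{Crit}^a_{\le d+1}$ onto the set of critical points of $\mathcal S_\varepsilon$ of action at most $a$ and index at most $d+1$. Each $u_\varepsilon$ is nondegenerate and tends to $u$ in $C^1$.*

b) *For all small $\varepsilon$ and all $j\le d$ there is a natural isomorphism*
$$\mathrm{HM}^a_j\cong\check H_j(\Lambda^a).$$
*For regular values $a<b$ these isomorphisms commute with the homomorphisms induced by inclusion.*

Thus $\mathrm{HM}^a_j$ is independent of $d$, $\varepsilon$ and the other choices. No singular map has to be counted. The **total Morse homology** is $\mathrm{HM}_*:=\varinjlim_a\mathrm{HM}^a_*$.

### 1.2 Total homology and Morse inequalities

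For a homomorphism $\rho:\pi_1(M)\to\Gamma:=\pi_1(N)$, let $Z(\rho)\subset\Gamma$ be the centralizer of its image.

**Theorem B (Total homology).** *Suppose that $N$ is simply connected, or that $N$ is $n$-regular and $\Gamma$ is finite. Then*
$$\varinjlim_a\check H_*(\Lambda^a)\cong\bigoplus_{[\rho]}H_*(BZ(\rho))\cong H_*\big(C^0(M,B\Gamma)\big),$$
*where the sum runs over conjugacy classes of homomorphisms. If $N$ is $n$-regular and $V$ is Morse, this is $\mathrm{HM}_*$.*

For $M=N=S^3$, for example, the Morse homology is that of a point, although $C^0(S^3,S^3)$ has infinitely many components.

**Theorem C (Morse inequalities).** *Take coefficients in a field.*

a) *If $N$ is $n$-regular, $V$ is Morse and $a$ is regular, then for all $j$*
$$\sum_{i=0}^j(-1)^{j-i}\,\#\mathrm{Crit}^a_i\ \ge\ \sum_{i=0}^j(-1)^{j-i}\dim\check H_i(\Lambda^a).$$
*If moreover $\Gamma$ is finite, there are at least $\dim H_j(C^0(M,B\Gamma))$ critical points of index $j$.*

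b) *If $N$ is $n$-regular and simply connected, there is $a_0>0$ with the following property. For each Morse $V$ with $\operatorname{vol}(M)\sup|V|\le a_0$ and each $j\ge1$, there are at least $\dim H_j(N)$ critical points of index $j+1$ with Dirichlet energy at least $a_0$.*

c) *Let $\Gamma$ be finite and nontrivial. If $N$ is $n$-regular, then for every $V$ there are critical points of arbitrarily large action. If $N$ merely has no nonconstant stable harmonic 2-sphere, there are stationary harmonic maps $M\to N$ of arbitrarily large energy, each smooth off a closed set of dimension at most $n-3$.*

By a), if $\Gamma=\mathbb Z/p$, then every index occurs. The last assertion applies, for all $n\ge 3$, to every closed 3-manifold $N$ of positive Ricci curvature that is not simply connected; see [KS, §1.1].

### 1.3 Past and future

Heat flow Morse homology for loops arose in [SW] and was computed in [W]. For surfaces, Morse theory has been developed by perturbation [SaU, U, MM], up to bubbling. In higher dimensions, Corlette and Wald [CW] used Morse theory for rotationally symmetric maps between spheres.

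The closest earlier work is by Karpukhin and Stern [KS]. For targets without stable minimal 2-spheres they prove a compactness theorem for Ginzburg–Landau critical points of bounded index. From it they obtain a nonconstant harmonic map of index at most $l+1$ whenever $\pi_l(N)\neq0$. They ask how harmonic maps of low index relate to the topology of $N$. Theorems A and B answer this for regular targets with finite fundamental group. To our knowledge no Morse complex or Morse inequalities were known for general domains of dimension $n\ge3$. For the area functional, Morse inequalities are due to Marques, Montezuma and Neves [MMN]. The degree zero part of Theorem B corresponds to the description of the components of $\Lambda$ by White [Wh] and Hang–Lin [HL].

Several tools are borrowed. The functional $\mathcal S_\varepsilon$ is that of Chen and Struwe [CS]. The idea of Theorem 2.4 comes from [Hs, KS], and its proof follows the blow-up analysis of [Lin, LW1]. The finite dimensional reduction is that of [AZ]. Homology of Čech type for weakly compact sublevel sets goes back to Morse [Mo]. Section 4 combines the opening of maps of Brezis and Li [BL] with an acyclic carrier argument of the kind used for homological stability.

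Two ideas are specific to this paper. First, the sublevel sets of $\mathcal S_\varepsilon$ decrease to $\Lambda^a$, and their homology stabilizes in each degree. Second, a cycle can be contracted one cell of $M$ at a time, with an energy bound independent of $\varepsilon$.

We do not compute the total homology for infinite $\Gamma$. We also do not describe $\partial$ by singular trajectories of the harmonic map heat flow. Surfaces are not covered, since Theorem 2.4 uses $n\ge3$.

## 2 Critical points of bounded index

**Outline.** Sections 2.1 and 2.2 show that critical points of $\mathcal S_\varepsilon$ of bounded action and index subconverge in $C^1$. Section 2.3 shows that each nondegenerate critical point of $\mathcal S_V$ is the limit of exactly one family of them.

**Hypothesis 2.1.**

- **(H1)** $T$ is a thin closed tubular neighborhood of $N$ with nearest point projection $\Pi$, and $\nu(y)=y-\Pi(y)$. The smooth function $W$ is positive off $N$. It equals $\frac12|\nu|^2$ on $T$ and $\frac12|y|^2$ for $|y|\ge R_0$. Thus $\nabla W=\nu$ on $T$.
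- **(H2)** The extension of $V$ is smooth and vanishes for $|y|\ge R_0$. From now on $\nabla V$ and $D^2V$ are Euclidean derivatives in $y$.

With $\Delta=\operatorname{div}\operatorname{grad}$, the critical points of $\mathcal S_\varepsilon$ solve
$$\Delta u=\varepsilon^{-2}\nabla W(u)-\nabla V(x,u).\tag{1}$$
They are smooth, and $|u|\le R_0$ by the maximum principle.

Let $\mathrm{II}$ be the second fundamental form of $N$ and $A_\nu$ the shape operator. For $y\in T$, the map $d\Pi(y)=1-D^2W(y)$ vanishes on the normal space at $\Pi(y)$ and equals $(1-A_{\nu})^{-1}$ on the tangent space. Hence it is symmetric and positive semidefinite, and
$$D^2W(y)(\xi,\xi)=|\xi^\perp|^2-\langle\mathrm{II}(\xi^\top,\xi^\top),\nu\rangle+O(|\nu|^2|\xi|^2).\tag{2}$$
The Hessian of $\mathcal S_V$ at a critical point $u$, on tangent fields along $u$, is
$$Q_u(\xi)=\int|d\xi|^2-\langle\mathrm{II}(\xi,\xi),\Delta u+\nabla V\rangle-D^2V(\xi,\xi).\tag{3}$$

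### 2.1 Normal component and Hessians

The first estimate is of a type familiar from [BBH].

**Lemma 2.2.** *For every $K$ there is $C$ with the following property. Let $\delta>0$, and let $v$ solve $\Delta_gv=\delta^{-2}\nabla W(v)-h$ on $B_2\subset\mathbb R^n$, for a metric $g$ that is $C^1$-close to the Euclidean one. Suppose $|v|,|dv|,|h|\le K$ and $\int\delta^{-2}W(v)\le K$. Then $\delta^{-2}|\nabla W(v)|\le C$ on $B_1$, and $\|v\|_{C^{1,1/2}(B_{1/2})}\le C$. For small $\delta$, moreover, $v(B_1)\subset T$ and $\delta^{-2}W(v)\le C\delta^2$ on $B_1$.*

*Proof.* Only small $\delta$ needs an argument. Then $v(B_{3/2})\subset T$, because $v$ is Lipschitz and $\int W(v)\le K\delta^2$. Since $d\Pi\,\nu=0$, the function $\Delta(\Pi\circ v)=-d\Pi\,h+d^2\Pi(dv,dv)$ is bounded. So $(\delta^{-2}-\Delta)\nu(v)$ is bounded on $B_{3/2}$.

Compare each component of $\nu(v)$ with the supersolution $C\delta^2+C\exp\big(c(|z|^2-\frac94)/\delta\big)$, where $c>0$ is small. This gives $|\nu(v)|\le C\delta^2$ on $B_1$. The rest follows from $L^p$ estimates. ∎

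**Lemma 2.3.** *Let $v_i$ solve (1) on a manifold $\Omega$ with parameters $\delta_i\to0$, for metrics and potentials that converge smoothly on compact sets. Suppose that $v_i\to v$ in $C^1_{\rm loc}$ with $v(\Omega)\subset N$, and that $\delta_i^{-2}\nu(v_i)$ is locally bounded. Then $v$ is a critical point for the limit data. With indices taken on compactly supported fields,*
$$\operatorname{ind}v\le\liminf\operatorname{ind}v_i.$$
*If $\Omega$ is closed, then also $\limsup(\operatorname{ind}+\operatorname{null})(v_i)\le(\operatorname{ind}+\operatorname{null})(v)$.*

*Proof.* By (1), the normal fields $\delta_i^{-2}\nu(v_i)$ converge to $\Delta v+\nabla V$, weak-$*$ in $L^\infty_{\rm loc}$. So this field is normal. Thus $v$ is a $C^1$ weak solution, hence smooth.

Let $Q_i$ be the Hessian at $v_i$. Given a compactly supported tangent field $\xi$ along $v$, let $\xi_i$ be its projection to $T_{\Pi v_i}N$. Then $Q_i(\xi_i)\to Q_v(\xi)$ by (2) and (3). This proves the first inequality.

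If $\Omega$ is closed, (2) gives $Q_i(\xi)\ge\int|d\xi|^2+\delta_i^{-2}|\xi^\perp|^2-C|\xi|^2$. So $L^2$-bounded fields $\xi_i$ with $Q_i(\xi_i)\le0$ subconverge to a tangent field $\xi$, weakly in $W^{1,2}$ and strongly in $L^2$. By (2), $Q_v(\xi)\le\liminf Q_i(\xi_i)\le0$. Apply this to $L^2$-orthonormal bases of subspaces on which $Q_i\le0$, and to their linear combinations. ∎

### 2.2 Compactness

**Theorem 2.4.** *Let $N$ be $n$-regular and $V$ arbitrary. Let $\varepsilon_i\to0$, and let $u_i$ be critical points of $\mathcal S_{\varepsilon_i}$ of action at most $a$ and index at most $d$. Then a subsequence converges in $C^1$ to a critical point $u$ of $\mathcal S_V$ of index at most $d$, and $\mathcal S_{\varepsilon_i}(u_i)\to\mathcal S_V(u)$.*

*Proof.* By Lemmas 2.2 and 2.3 it suffices to bound $\sup|du_i|$.

Pair (1) with $du(X)$ for a vector field $X$ on $M$. This gives
$$\int e_\varepsilon(u)\operatorname{div}X-\langle du\circ\nabla X,du\rangle=-\int\langle\nabla V,du(X)\rangle.\tag{4}$$
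Let $\Theta(r)=r^{2-n}\int_{B_r(x)}e_\varepsilon(u)$. With $X=r\partial_r$, cut off to a geodesic ball, we obtain
$$\Theta'(r)=r^{2-n}\int_{\partial B_r}|\partial_ru|^2+2r^{1-n}\int_{B_r}\varepsilon^{-2}W(u)+O(1+\Theta).\tag{5}$$
Hence $\Theta\le K$ for all $u_i$, all $x$ and all small $r$, and the error term in (5) is bounded.

A **blow-up sequence** consists of a subsequence of $(u_i)$, scales $r_i\to0$, and embeddings $\phi_i$ into $M$ of open sets exhausting $\mathbb R^n$. We require that $r_i^{-2}\phi_i^*g$ converges in $C^\infty_{\rm loc}$ to the Euclidean metric. The maps $v_i=u_i\circ\phi_i$ solve (1) with parameter $\delta_i=\varepsilon_i/r_i$ and potential $r_i^2V$. After passing to a subsequence, $\delta_i\to\delta\in[0,\infty]$, and the measures $\mu_i=e_{\delta_i}(v_i)\,d\mathrm{vol}$ converge to a Radon measure $\mu$.

If $\sup|du_i|$ were unbounded, we could rescale at maximum points. By Lemma 2.2 this gives a blow-up sequence with $\mu\neq0$. We show that no such sequence exists.

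By (5), the ratio $\theta(y,r)=r^{2-n}\mu(B_r(y))$ is nondecreasing in $r$ and at most $K$. For almost all $s<r$,
$$\theta(y,r)-\theta(y,s)=\lim_i\Big[\int_{B_r(y)\setminus B_s(y)}\frac{|\partial_{\rm rad}v_i|^2}{|z-y|^{n-2}}+2\int_s^r t^{1-n}\!\int_{B_t(y)}\delta_i^{-2}W(v_i)\,dt\Big].\tag{6}$$
Put $\theta(y)=\lim_{r\to0}\theta(y,r)$. By a diagonal argument, every limit of rescalings of $\mu$ is again the measure of a blow-up sequence.

**Step 1 (Small density).** *There is $\eta>0$, the same for all blow-up sequences, such that $dv_i$ is uniformly bounded near each point $y$ with $\theta(y)<\eta$.*

By Lemma 2.2 there is $\eta>0$ such that $\mu'(B_1)\ge\eta$ for every blow-up sequence with $|dv_i'(0)|=1$ and $|dv'_i|\le3$ on $B_2$. Choose $r$ and a small $s$ with $(r/(r-2s))^{n-2}\theta(y,r)<\eta$.

Suppose $dv_i$ is unbounded on $B_{s/2}(y)$. Maximize $(s-|z-y|)|dv_i(z)|$ over $B_s(y)$ at $z_i$, and rescale there by $|dv_i(z_i)|^{-1}$. The result is a sequence $v_i'$ as above. But (5) gives $\mu'(B_1)\le(r/(r-2s))^{n-2}\theta(y,r)<\eta$, a contradiction.

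So on the open set $\{\theta<\eta\}$ the densities of the $\mu_i$ are locally uniformly bounded, $\theta=0$, and a subsequence of $v_i$ converges in $C^1_{\rm loc}$.

**Step 2 (Maximal symmetry).** Call a blow-up sequence **$m$-symmetric** if, after a rotation, $\partial_\alpha v_i\to0$ in $L^2_{\rm loc}$ for $\alpha\le m$. Then (4) with $X=\varphi\,\partial_\alpha$ shows that $\mu$ is invariant under translations along $\mathbb R^m$. Since $\mu(B_r)\le Kr^{n-2}$, a nonzero $\mu$ requires $m\le n-2$.

Assume that some blow-up sequence has $\mu\ne0$, and choose one with $m$ maximal. Rescale $\mu$ from radii tending to infinity. The diagonal sequence can be chosen $m$-symmetric, so we may assume that $\theta(0,r)=\theta_0>0$ for all $r$. By (6), $\partial_{\rm rad}v_i\to0$ in $L^2_{\rm loc}(\mathbb R^n\setminus0)$ and $\delta_i^{-2}W(v_i)\to0$ in $L^1_{\rm loc}$.

Let $y\notin\mathbb R^m$. On $B_t(y)$ the radial direction differs from $y/|y|$ by $O(t)$. Hence
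$$\limsup_i\ t^{2-n}\int_{B_t(y)}|\partial_{y/|y|}v_i|^2=O(t^2).$$
If $\theta(y)>0$, rescaling at $y$ with $t\to0$ would give an $(m+1)$-symmetric sequence with nonzero measure. So $\theta(y)=0$.

Write points as $(s,w)\in\mathbb R^m\times\mathbb R^{n-m}$. By Step 1, $v_i$ subconverges in $C^1_{\rm loc}(\{w\neq0\})$ to a map $v=\omega(w/|w|)$, and $\mu=\frac12|dv|^2$ on that set.

**Step 3 (Finite index implies stability).** Consider a harmonic map $v(w)$ that has finite index when viewed as a function of $(s,w)$. Assume that $m\ge1$ or that $v$ is a cone. Then $v(w)$ is stable.

Indeed, if $\xi(w)$ is a compactly supported negative direction, then so is $\chi(s/R)\xi(w)$ for a cutoff function $\chi$ and large $R$. Its translates in $s$, or its dilates if $m=0$, include infinitely many negative directions with disjoint supports.

**Step 4 (The case $m\le n-3$).** If $\delta>0$, then $\Delta v=0$, since either $\delta=\infty$ or $W(v)=0$. So $\omega$ is constant. If $\delta=0$, then $v$ is a harmonic map to $N$ of index at most $d$, by Lemma 2.3. Its cone is stable by Step 3, so $\omega$ is constant by $n$-regularity.

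In both cases $\mu$ is supported on $\mathbb R^m$. The bound $\mu(B_r(y))\le Kr^{n-2}$ and $m<n-2$ now force $\mu=0$, a contradiction.

**Step 5 (The case $m=n-2$).** Here $\theta(s,0)=\theta_0$ for all $s$, and $\theta_0\ge\eta$ by Step 1. The functions
$$k_i(s)=\sum_{\alpha\le m}\int_{|w|<2}|\partial_\alpha v_i(s,w)|^2dw$$
tend to zero in $L^1(\{|s|<2\})$. The weak type estimate for the maximal function gives points $|s_i|<1$ with
$$\sup_{t\le1}\ t^{2-n}\int_{|s-s_i|<t}k_i\longrightarrow0.\tag{7}$$

The continuous function $q_i(t)=\max_{|w|\le1}t^{2-n}\mu_i(B_t(s_i,w))$ tends to zero as $t\to0$. For fixed $t$ we have $\liminf_i q_i(t)\ge\eta$. So there are $t_i\to0$ with $q_i(t_i)=\eta/2$. The maximum is attained at points $w_i$, and $w_i\to0$ because the densities are locally bounded off $\mathbb R^m$.

Rescale at $(s_i,w_i)$ by $t_i$. The new sequence $v_i'$ is $(n-2)$-symmetric by (7). Its measure $\mu'$ is nonzero and satisfies $\mu'(B_1(0,w))\le\eta/2$ for all $w$. By translation invariance, its density is below $\eta$ everywhere. Hence $v'_i$ subconverges in $C^1_{\rm loc}(\mathbb R^n)$ to a bounded map $v'(w)$. The growth bound on $\mu'$ shows that $v'$ has finite energy on $\mathbb R^2$.

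Let $\delta'$ be the new limit parameter. If $0<\delta'<\infty$, then $W(v')=0$, since otherwise the last term of (6) would grow like $\log r$. So for $\delta'>0$ the map $v'$ is a bounded harmonic function and $\mu'=0$, which is false.

Thus $\delta'=0$, and $v':\mathbb R^2\to N$ is a nonconstant harmonic map of finite energy. It is stable by Lemma 2.3 and Step 3, because $m=n-2\ge1$. It extends to a harmonic 2-sphere [SaU], which is stable because a point has zero capacity. This contradicts $n$-regularity. ∎

### 2.3 Continuation of nondegenerate critical points

**Proposition 2.5.** *Let $u$ be a nondegenerate critical point of $\mathcal S_V$. There is a neighborhood $\mathcal U$ of $u$ in $C^1(M,\mathbb R^L)$ that contains no other critical point of $\mathcal S_V$ and, for small $\varepsilon$, exactly one critical point $u_\varepsilon$ of $\mathcal S_\varepsilon$. As $\varepsilon\to0$, we have $u_\varepsilon\to u$ in $C^1$ and $\mathcal S_\varepsilon(u_\varepsilon)\to\mathcal S_V(u)$. For small $\varepsilon$, $u_\varepsilon$ is nondegenerate and has the same index as $u$.*

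*Proof.* Put $R_\varepsilon=(\varepsilon^{-2}-\Delta)^{-1}:C^0\to C^1$ and $R_0=0$. The maximum principle gives $\|R_\varepsilon h\|_\infty\le\varepsilon^2\|h\|_\infty$, hence $\|\Delta R_\varepsilon h\|_\infty\le2\|h\|_\infty$. By interpolation, $\|R_\varepsilon\|=O(\varepsilon)$.

For $C^1$ maps $w$ into the interior of $T$, define
$$G(w)=\nabla V(x,w),\qquad B(w)=d^2\Pi(w)(dw,dw)-d\Pi(w)G(w),$$
$$\Phi_\varepsilon(w)=R_1\big(\Pi(w)-B(w)\big)+R_\varepsilon\big(G(w)+B(w)\big).$$

**Step 1.** *For $0<\varepsilon\le1$ the fixed points of $\Phi_\varepsilon$ are the solutions of (1).*

If $w$ solves (1), then $\Delta\Pi(w)=B$ and $(\varepsilon^{-2}-\Delta)\nu(w)=G+B$. So $w=\Phi_\varepsilon(w)$.

Conversely, let $w=\Phi_\varepsilon(w)$ and put
$$\zeta=R_1(\Pi(w)-B)-\Pi(w)=\nu(w)-R_\varepsilon(G+B).$$
Then $\Delta w=\varepsilon^{-2}\nu(w)-G+(1-\varepsilon^{-2})\zeta$. Therefore $\Delta\Pi(w)=B+(1-\varepsilon^{-2})d\Pi(w)\zeta$, and
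$$\Delta\zeta=\zeta+(\varepsilon^{-2}-1)\,d\Pi(w)\zeta.$$
Since $d\Pi\ge0$, pairing with $\zeta$ gives $\zeta=0$. So $w$ solves (1).

**Step 2.** *Critical points of $\mathcal S_V$ are fixed by $\Phi_0$, and $1-D\Phi_0(u)$ is invertible.*

The equation $w=\Phi_0(w)$ means $F(w):=\Delta w-\nu(w)-B(w)=0$. Put $\mathcal T(w)=d\Pi(w)(\Delta w+G(w))$. This field is tangent to $N$ at $\Pi(w)$, and for $N$-valued $w$ it is the left side of the critical point equation. The chain rule gives
$$\Delta\nu(w)=F(w)+\nu(w)-\mathcal T(w).$$
This proves the first assertion.

If $DF(u)\xi=0$, then $\Delta\xi^\perp=\xi^\perp-D\mathcal T(u)\xi$. The last term is tangent along $u$, because $\mathcal T(u)=0$. Pairing with $\xi^\perp$ gives $\xi^\perp=0$. Hence $\xi$ is a Jacobi field, and $\xi=0$. So $1-D\Phi_0(u)$ is injective. It is invertible since $R_1$ is compact.

**Step 3.** Near $u$, the maps $\Phi_\varepsilon$ and their derivatives converge uniformly to those of $\Phi_0$. The implicit function theorem gives $\mathcal U$, the unique fixed point $u_\varepsilon$, and its convergence. We have $\nu(u_\varepsilon)=R_\varepsilon(G+B)=O(\varepsilon^2)$. So the actions converge, and Lemma 2.3 yields the assertions on index and nullity. ∎

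### 2.4 Generic potentials and examples

**Lemma 2.6.** *Morse potentials are residual in $C^\infty(M\times N)$.*

*Proof.* Fix $R\in\mathbb N$. The critical points with $|du|\le R$ form a compact set in $C^\infty$ that depends upper semicontinuously on $V$. So the potentials for which they are all nondegenerate form an open set.

For density, note that every section of $u^*TN$ has the form $\nabla V'(x,u(x))$. By compactness there is a finite dimensional space $P$ of potentials such that $(u,V')\mapsto\tau(u)+\nabla(V+V')(x,u)$, $V'\in P$, is transverse to zero near that compact set and near $V'=0$. There the zero set is a finite dimensional manifold. Apply Sard's theorem to its projection to $P$, and intersect over $R$. ∎

**Lemma 2.7.** *For $k\ge3$, every metric on $S^k$ that is $C^2$-close to the round one is 3-regular.*

*Proof.* We use the test fields of [SU3]. Let $Z_\alpha$ be the tangential parts of the coordinate fields of $\mathbb R^{k+1}$. Test the cone over $\omega:S^2\to S^k$ with $\varphi(r)Z_\alpha\circ\omega$ and sum over $\alpha$. For the round metric, stability gives
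$$(k-2)\int_{S^2}|d\omega|^2\int\varphi^2dr\le4\pi k\int\varphi'^2r^2dr.$$
The sharp Hardy inequality yields $(k-2)\int|d\omega|^2\le\pi k$. But $\int|d\omega|^2\ge8\pi$ for nonconstant $\omega$, by Gauss–Bonnet. These two bounds are incompatible with room to spare, and their constants are $C^2$-continuous in the metric. ∎

## 3 Sublevel sets and natural isomorphism

Give the sets
$$Y^c_\varepsilon=\{u\in W^{1,2}(M,\mathbb R^L)\mid\mathcal S_\varepsilon(u)<c\}$$
the $L^2$ topology. They shrink as $c$ and $\varepsilon$ decrease, and $\Lambda^a=\bigcap_{c>a,\ \varepsilon>0}Y^c_\varepsilon$.

### 3.1 Finite dimensional reduction

**Lemma 3.1.** *For each $\varepsilon$ there are a finite dimensional vector space $H_-$ and a smooth embedding $\sigma:H_-\to W^{1,2}(M,\mathbb R^L)$ with the following properties. The function $f_\varepsilon=\mathcal S_\varepsilon\circ\sigma$ is smooth, proper and bounded below. The map $\sigma$ identifies the critical points of $f_\varepsilon$ and $\mathcal S_\varepsilon$, preserving index and nullity. For each $c$, $\sigma:\{f_\varepsilon<c\}\to Y^c_\varepsilon$ is a homotopy equivalence.*

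*Proof.* The $y$-Hessian of $\varepsilon^{-2}W-V$ is bounded by some $\kappa$. Let $H_-$ be the sum of the eigenspaces of $-\Delta$ with eigenvalue at most $2\kappa+1$, and let $H_+$ be its orthogonal complement. On each affine space $p+H_+$ the functional $\mathcal S_\varepsilon$ is uniformly convex. Let $\sigma(p)$ be its unique minimizer there.

Elliptic regularity and the implicit function theorem in $C^{2,\alpha}$ show that $\sigma$ is smooth. Coercivity of $\mathcal S_\varepsilon$ makes $f_\varepsilon$ proper and bounded below. At a critical point, the Hessian of $\mathcal S_\varepsilon$ is the direct sum of that of $f_\varepsilon$ and a positive form on $H_+$. Finally, the linear homotopy from $p+q$ to $\sigma(p)$ is $L^2$-continuous and does not increase $\mathcal S_\varepsilon$. ∎

**Lemma 3.2.** *If $\mathcal S_\varepsilon$ has no critical point of index at most $d+1$ with action in $[c,c']$, then $H_j(Y^c_\varepsilon)\to H_j(Y^{c'}_\varepsilon)$ is bijective for $j\le d$.*

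*Proof.* The critical points of $f_\varepsilon$ of index at most $d+1$ form a closed set. So the hypothesis holds on a slightly larger interval.

Between two regular values in that interval, perturb $f_\varepsilon$ in $C^2$ to a Morse function. Its critical points there have index at least $d+2$, and attaching such cells does not change $H_j$ for $j\le d$. Now exhaust the two open sublevel sets by compact regular ones. ∎

### 3.2 Passing to the limit

**Lemma 3.3.** *Inclusion induces an isomorphism $\displaystyle\varprojlim_{c\downarrow a,\ \varepsilon\downarrow0}H_*(Y^c_\varepsilon)\cong\check H_*(\Lambda^a)$.*

*Proof.* By Rellich's theorem and lower semicontinuity, each open neighborhood $O_1$ of $\Lambda^a$ in $L^2$ contains some $Y^c_\varepsilon$ with $c>a$. Fix such a pair and a number $c'\in(a,c)$.

The operator $P_s=e^{s\Delta}$ does not increase the Dirichlet integral and satisfies $\|P_su-u\|_{L^2}\le\sqrt s\,\|du\|_{L^2}$. For $s>0$ it maps $L^2$ continuously to $W^{1,2}$. The zeroth order part of $\mathcal S_\varepsilon$ is uniformly continuous on bounded subsets of $L^2$. So for small $s$ the homotopy $(P_{ts})_{t\in[0,1]}$ maps $Y^{c'}_\varepsilon$ into $Y^c_\varepsilon$.

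By compactness of $\Lambda^a$, there is a neighborhood $O$ of $\Lambda^a$ that $P_s$ maps into $Y^c_\varepsilon$ and that the homotopy maps into $O_1$. Choose $Y^{c''}_{\varepsilon''}\subset O\cap Y^{c'}_\varepsilon$ with $c''>a$. In the chain
$$Y^{c''}_{\varepsilon''}\hookrightarrow O\xrightarrow{\ P_s\ }Y^c_\varepsilon\hookrightarrow O_1,$$
both compositions of two consecutive maps are homotopic to inclusions. Hence the two inverse systems are pro-isomorphic and have the same limit. ∎

**Proposition 3.4 (Stabilization).** *Let $N$ be $n$-regular and $V$ arbitrary. Suppose that no critical point of index at most $d+1$ has action in $[a,b]$, where $a\le b$. Then there are $\beta,\varepsilon_0>0$ such that all inclusions among the sets*
$$Y^c_\varepsilon,\qquad a-\beta\le c\le b+\beta,\quad\varepsilon\le\varepsilon_0,$$
*are bijective on $H_j$ for $j\le d$. These groups are therefore naturally isomorphic to $\check H_j(\Lambda^a)$ and to $\check H_j(\Lambda^b)$.*

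*Proof.* By Theorem 2.4 there are $\beta,\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$, no critical point of $\mathcal S_\varepsilon$ of index at most $d+1$ has action in $[a-\beta,b+\beta]$. So Lemma 3.2 covers changes of $c$.

For $\varepsilon'<\varepsilon$ we have
$$0\le\mathcal S_{\varepsilon'}-\mathcal S_\varepsilon\le\big((\varepsilon/\varepsilon')^2-1\big)\big(\mathcal S_\varepsilon+\operatorname{vol}(M)\sup|V|\big).$$
Hence, if $\varepsilon/\varepsilon'$ is below a fixed constant larger than one,
$$Y^a_{\varepsilon'}\subset Y^a_\varepsilon\subset Y^{a+\beta}_{\varepsilon'}\subset Y^{a+\beta}_\varepsilon.$$
Both compositions of two consecutive inclusions are bijective on $H_j$. So the middle inclusion is bijective, and then so are the other two. Iterate to reach any ratio $\varepsilon/\varepsilon'$, and apply Lemma 3.3. ∎

*Proof of Theorem A.* a) Suppose that $\mathrm{Crit}^a_j$ contains infinitely many distinct elements $u^k$. By Proposition 2.5 there are critical points of $\mathcal S_{\varepsilon_k}$, with $\varepsilon_k\to0$, that have index $j$ and bounded action and lie within $1/k$ of $u^k$ in $C^1$. By Theorem 2.4, the $u^k$ subconverge in $C^1$ to a critical point. But critical points are isolated. So $\mathrm{Crit}^a_j$ is finite.

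Since $a$ is regular, Proposition 2.5 gives the injection $u\mapsto u_\varepsilon$ for small $\varepsilon$. Suppose that it fails to be onto along a sequence $\varepsilon_i\to0$. By Theorem 2.4 the missed points subconverge to some $u\in\mathrm{Crit}^a_{\le d+1}$. This contradicts the uniqueness in Proposition 2.5.

b) Let $a\le b$ be regular. Apply Proposition 3.4 to $[a,a]$ and to $[b,b]$, and fix a small $\varepsilon$. Choose regular values $a'\le b'$ of $f_\varepsilon$ within $\beta$ of $a$ and $b$.

The critical set of $f_\varepsilon$ in $\{f_\varepsilon\le b'\}$ consists of the nondegenerate points $u_\varepsilon$ and a compact set of points of index at least $d+2$. A small $C^2$ perturbation near the latter set makes $f_\varepsilon$ Morse on $\{f_\varepsilon\le b'\}$. It creates no point of index at most $d+1$, and it does not change the sublevel sets at $a'$ and $b'$.

In degrees at most $d+1$, the two Morse complexes are then $\mathrm{CM}^a_*\subset\mathrm{CM}^b_*$. Finite dimensional Morse theory [AM], Lemma 3.1 and Proposition 3.4 give, for $j\le d$,
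$$\mathrm{HM}^a_j\cong H_j(\{f_\varepsilon\le a'\})\cong H_j(Y^{a'}_\varepsilon)\cong\check H_j(\Lambda^a).$$
The same holds for $b$, and each isomorphism commutes with inclusion. ∎

## 4 Contraction of cycles and total homology

**Outline.** We make a cycle of maps agree with a fixed map near one simplex of $M$ after another. Energy may concentrate along any given simplex. So each member of the cycle is first modified along a parallel copy of the simplex that is good for it. Induction on the degree then reconciles the different choices.

Let $\Gamma$ be finite. Embed the universal cover $\tilde N$ isometrically and equivariantly in an orthogonal representation $\mathbb R^{L'}$ of $\Gamma$ [MoS]. A homomorphism $\rho:\pi_1(M)\to\Gamma$ determines a flat bundle $E\to M$ with fiber $\mathbb R^{L'}$, and a subbundle with fiber $\tilde N$. The group $G=Z(\rho)$ acts on $E$, freely on the subbundle.

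Assume that $\rho$ is induced by a continuous map. Then the subbundle has a smooth section $u_0$.

In Sections 4.1 and 4.2 we take $V=0$ and $W=\frac12\operatorname{dist}(\cdot,\tilde N)^2$, and we define $\mathcal S_\varepsilon$ on $W^{1,2}$ sections of $E$. For compact $A\subset M$ and $a>1+\frac12\int|du_0|^2$, put
$$Y^a_\varepsilon(A)=\{u\mid\mathcal S_\varepsilon(u)<a,\ u=u_0\text{ on the }\tfrac1a\text{-neighborhood of }A\},$$
with the $L^2$ topology. These spaces grow with $a$ and shrink as $A$ grows.

### 4.1 Uniform acyclicity

**Proposition 4.1.** *For every $d\ge0$, every compact $A$ and every $a$, there are $b\ge a$ and $\varepsilon_0>0$ such that $Y^a_\varepsilon(A)\to Y^b_\varepsilon(A)$ is zero on reduced homology $\tilde H_d$ for all $\varepsilon\le\varepsilon_0$.*

*Proof.* We use induction on $d$. So assume the assertion in all degrees below $d$, for all $A$ and $a$. Call a constant **controlled** if it is independent of $\varepsilon$ and of the cycle under consideration. The constants $C$ and $b$ below are controlled and may grow from line to line.

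**Step 1 (Reduction to one cell).** Choose a fine smooth triangulation of $M$ and a subcomplex $A_0\supset A$ inside the $\frac1{2a}$-neighborhood of $A$. Then $Y^a_\varepsilon(A)\subset Y^{2a}_\varepsilon(A_0)\subset Y^{2a}_\varepsilon(A)$. Pass from $A_0$ to $M$ by adding one simplex at a time, in order of dimension.

Since $Y^b_\varepsilon(M)=\{u_0\}$, it suffices to treat one such addition. Let $\sigma$ be a simplex of dimension $i$ that meets a subcomplex $A_k$ exactly in $\partial\sigma$. We show that every reduced $d$-cycle in $Y^a_\varepsilon(A_k)$ is homologous in $Y^b_\varepsilon(A_k)$ to a cycle in $Y^b_\varepsilon(A_k\cup\sigma)$.

Put $m=n-i$. Choose an embedded product $D=D^i\times D^m\subset M\setminus A_k$ of closed unit disks, with coordinates $(x,z)$ and $D\cap\sigma=D^i\times0$. Take it long in $x$ and thin in $z$, so that
$$A'=A_k\cup\overline{\sigma\setminus D}\cup\{(x,z)\in D\mid|x|\ge\tfrac12\}$$
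lies in the $\frac1{2a}$-neighborhood of $A_k$. After doubling $a$, we may replace $A_k$ by $A'$. For $i=0$, all conditions on $x$ are void.

Trivialize $E$ over $D$ and fix $y_0\in\tilde N$. Since $D$ is contractible, isotopy extension gives diffeomorphisms of $\mathbb R^{L'}$, depending smoothly on $p\in D$, that preserve $\tilde N$, are the identity outside a fixed ball, and send $u_0(p)$ to $y_0$. Applying them changes $1+e_\varepsilon$ by a bounded factor. So does passing to the Euclidean metric on $D$. We may thus compute on $D$ with the Euclidean metric and with $u_0\equiv y_0$.

Every $u\in Y^a_\varepsilon(A')$ equals $y_0$ for $|x|\ge x_0$, for a controlled $x_0<\frac12$. The deformations of $u|_D$ below preserve this property, and they leave $u$ unchanged near $|z|=1$. Hence they keep $u=u_0$ on a controlled neighborhood of $A'$.

If $i=n$, extend $u|_D$ by $y_0$ and use the homotopy $u(x/s)$, $s\downarrow0$. It is continuous in $L^2$, ends at $y_0$, and does not increase the energy on $D$. This settles the case $i=n$. From now on $m\ge1$.

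**Step 2 (Good slices).** Represent the cycle by a simplicial cycle on a finite complex $K$ of dimension at most $d$, and a continuous map $f:K\to Y^a_\varepsilon(A')$.

Let $J$ be a mollifier, defined with a partition of unity, at a scale below $\varepsilon$ and $\frac1{2a}$. It is uniformly bounded on $W^{1,2}$, and $\|J\xi-\xi\|_{L^2}\le C\varepsilon\|\xi\|_{W^{1,2}}$. So the linear homotopy from $u$ to $u_0+J(u-u_0)$ has controlled energy. After enlarging $a$, we may therefore assume that $f$ is continuous into the $C^1$ sections.

Subdivide $K$ finely and let $K'$ be the barycentric subdivision. For each vertex $v$ of $K'$ and each $t$ in its closed star, we can arrange that on $D$
$$|f(t)-f(v)|\le\varepsilon,\qquad|df(t)-df(v)|\le1.$$
Then $e_\varepsilon(f(t))\le C(1+e_\varepsilon(f(v)))$ pointwise. The **color** $c\in\{0,\dots,d\}$ of $v$ is the dimension of the simplex of $K$ whose barycenter is $v$. The vertices of any one simplex of $K'$ have distinct colors.

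Fix balls $B(z_c,5r)$, $c=0,\dots,d$, with disjoint closures in the interior of $D^m$. The function $|z|^{1-m}$ is locally integrable on $\mathbb R^m$. By averaging, for each vertex $v$ of color $c$ there is $z_v\in B(z_c,r)$ such that, for all $t$ in the star of $v$,
$$\int_{D^i}e_\varepsilon(f(t))(x,z_v)\,dx+\int_De_\varepsilon(f(t))\,|z-z_v|^{1-m}\,dx\,dz\le C.\tag{8}$$

**Step 3 (Contracting a slice).** Let $w_t=f(t)(\cdot,z_v)$ for $t$ in the star of $v$. We construct homotopies $H_s:D^i\to\mathbb R^{L'}$ from $H_0=w_t$ to $H_1=y_0$. They are $L^2$-continuous in $(s,t)$, equal $y_0$ for $|x|\ge x_0$, and satisfy
$$\operatorname*{ess\,sup}_s\int_{D^i}e_\varepsilon(H_s)+|\partial_sH_s|^2\le C.\tag{9}$$

If $i\ge2$, put $H_s(x)=w_t(x/(1-s))$, with $w_t$ extended by $y_0$. The integral in (9) is at most $C(1-s)^{i-2}$ by (8).

If $i\le1$, then (8) gives $\operatorname{dist}(w_v,\tilde N)\le C\sqrt\varepsilon$ everywhere. For $i=1$ this uses the resulting $C^{0,1/2}$ bound on $w_v$. So the nearest point projection $\Pi w_v$ to $\tilde N$ is defined for $\varepsilon\le\varepsilon_0$. First interpolate linearly from $w_t$ to $\Pi w_v$. This obeys (9), because $|w_t-\Pi w_v|\le\varepsilon+\operatorname{dist}(w_v,\tilde N)$.

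For $i=0$, continue along a minimizing geodesic to $y_0$. For $i=1$, $\Pi w_v$ is a loop based at $y_0$ of controlled $W^{1,2}$ norm. Such loops are precompact in $C^0$. So $\Pi w_v$ is $C^0$-close to a member of a fixed finite list of smooth based loops. Pass to that member by projected linear interpolation. Then use a fixed smooth based null-homotopy, which exists since $\tilde N$ is simply connected.

**Step 4 (The local move).** For $t$ in the star of $v$ we deform $u=f(t)$ inside $D^i\times B(z_v,4r)$, in two stages.

First, for $\tau\in[0,1]$, let $\psi_\tau$ be the radial map about $z_v$ that collapses $B(z_v,3r\tau)$ to $z_v$, is the identity outside $B(z_v,4r)$, and is affine in the radius in between. It is 4-Lipschitz. In polar coordinates about $z_v$, the energy of $u(x,\psi_\tau(z))$ is bounded by a controlled multiple of the left side of (8). At $\tau=1$ this map equals $w_t(x)$ for $z\in B(z_v,3r)$.

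Second, take a cutoff function $\chi$ supported in $B(z_v,3r)$ and equal to one on $B(z_v,2r)$. Over $B(z_v,3r)$ use the homotopy $H_{\tau\chi(z)}(x)$, $\tau\in[0,1]$. By (9) these maps lie in $W^{1,2}$ and have controlled energy.

Call the concatenated deformation $\Psi^v_\tau$, $\tau\in[0,1]$. It is $L^2$-continuous in $(t,\tau)$. It is supported in $D^i\times B(z_c,5r)$, and its end result equals $y_0$ on $D^i\times B(z_c,r)$.

**Step 5 (Patching).** Let $\lambda_v$ be the barycentric coordinates on $K'$, and put $\tau_v=\min\{1,(d+1)\lambda_v\}$. At each $t$, at most one vertex of each color has $\tau_v(t)>0$, and at least one vertex has $\tau_v(t)=1$. Moves of different colors have disjoint supports. So we may apply all the $\Psi^v_{s\tau_v(t)}$ to $f(t)$ simultaneously, for $s\in[0,1]$. This is a homotopy of controlled energy. Call its end $f$ again.

Let $K_c$ be the set where $\tau_v=1$ for some vertex $v$ of color $c$. After a subdivision, the $K_c$ are subcomplexes that cover $K$. For nonempty $S\subset\{0,\dots,d\}$ put
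$$A_S=A'\cup\bigcup_{c\in S}D^i\times\overline{B(z_c,r/2)}.$$
For a simplex $\kappa$, put $S(\kappa)=\{c\mid\kappa\subset K_c\}$. This set is nonempty, and it can only grow on passing to a face. For a controlled $b_0$ we have $f(\kappa)\subset Y^{b_0}_\varepsilon(A_{S(\kappa)})$.

By induction there are controlled $b_0\le\dots\le b_d$ such that $Y^{b_q}_\varepsilon(A_S)\to Y^{b_{q+1}}_\varepsilon(A_S)$ is zero on $\tilde H_q$, for all $S$, all $q<d$ and all small $\varepsilon$.

Order the vertices. Let $\bar f\kappa$ be the singular simplex $f|_\kappa$ if $\dim\kappa>0$, and the chain $f(\kappa)-u_0$ if $\kappa$ is a vertex. By induction on $q=\dim\kappa<d$, choose $(q+1)$-chains $h\kappa$ in $Y^{b_{q+1}}_\varepsilon(A_{S(\kappa)})$ with
$$\partial h\kappa=\bar f\kappa-h\partial\kappa.$$
This is possible because the right side is a reduced cycle in $Y^{b_q}_\varepsilon(A_{S(\kappa)})$.

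For a $d$-simplex $\kappa$, the chain $\bar f\kappa-h\partial\kappa$ is a reduced cycle in $Y^{b_d}_\varepsilon(A_{S(\kappa)})$. Sum these with the coefficients of our simplicial cycle. The terms containing $h$ cancel. So our cycle is a sum of reduced cycles, each of which lies in one of the spaces $Y^{b_d}_\varepsilon(A_{\{c\}})$.

**Step 6 (Moving back to the simplex).** For each $c$, fix an isotopy $\vartheta_\tau$ of $D^m$, supported in the interior, such that $\vartheta_1$ maps a neighborhood of $0$ into $B(z_c,r/2)$. The homotopy $u(x,\vartheta_\tau(z))$ deforms $Y^{b_d}_\varepsilon(A_{\{c\}})$ within $Y^b_\varepsilon(A')$ into $Y^b_\varepsilon(A'\cup\sigma)$. This proves the assertion of Step 1. ∎

### 4.2 Proof of Theorem B

We may take $V=0$, because a change of potential shifts the action by a bounded amount.

**Step 1.** *Every $\rho$ is induced by a continuous map.*

This is trivial if $\Gamma=1$, so let $N$ be $n$-regular. Given a smooth map $S^j\to N$ with $2\le j\le n-1$, minimize the energy among its $W^{1,2}$ extensions to the ball. Its cone is a competitor.

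By Schoen and Uhlenbeck [SU1, SU2], a minimizer with smooth boundary values is smooth up to the boundary, provided all minimizing cones with an isolated singularity in dimensions $3,\dots,j+1$ are constant. Minimizing cones are stable, so this applies. Hence $\pi_j(N)=0$ for $2\le j\le n-1$. A map on the 2-skeleton of $M$ that induces $\rho$ therefore extends to $M$.

**Step 2.** *Lifting.*

On a ball, every $W^{1,2}$ map to $N$ has a $W^{1,2}$ lift to $\tilde N$, unique up to a deck transformation [BC]. So each $u\in\Lambda$ has a monodromy $\rho$, defined up to conjugacy. It lifts to a section of the corresponding $\tilde N$-bundle, uniquely up to $Z(\rho)$.

Let $\tilde\Lambda^a_\rho$ be the compact space of such sections with energy at most $a$. There are finitely many $\rho$, and the map
$$\bigsqcup_{[\rho]}\tilde\Lambda^a_\rho/Z(\rho)\longrightarrow\Lambda^a$$
is a continuous bijection of compact Hausdorff spaces. So it is a homeomorphism.

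Fix $\rho$ and write $Y^c_\varepsilon=Y^c_\varepsilon(\emptyset)$. The group $G$ acts freely on $Y^c_\varepsilon$ for small $\varepsilon$, since the fixed points of its nontrivial elements have positive distance from $\tilde N$. The proof of Lemma 3.3 applies to sections of $E$ and is $G$-equivariant. Hence
$$\check H_d(\tilde\Lambda^a_\rho/G)=\varprojlim_{c\downarrow a,\ \varepsilon\downarrow0}H_d(Y^c_\varepsilon/G).\tag{10}$$
The coverings $Y^c_\varepsilon\to Y^c_\varepsilon/G$ define compatible homomorphisms $\gamma:H_d(Y^c_\varepsilon/G)\to H_d(BG)$.

**Step 3.** *For every large $a$ there is $b$ such that, for all small $\varepsilon$, the map $\gamma$ is onto at level $b$, and its kernel at level $a$ maps to zero at level $b$.*

By Proposition 4.1, choose $a=a_0\le\dots\le a_{d+1}=b$ such that $Y^{a_q}_\varepsilon\to Y^{a_{q+1}}_\varepsilon$ is zero on $\tilde H_q$. Let $F_*$ be a free resolution of the coefficient ring over the group ring of $G$. The singular chain groups of $Y^c_\varepsilon$ are free over that ring. The map $\gamma$ is induced by an equivariant chain map $\gamma_\#:C_*(Y^b_\varepsilon)\to F_*$ that preserves augmentations.

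Define, one basis element at a time, an equivariant chain map $\iota:F_q\to C_q(Y^{a_q}_\varepsilon)$ for $q\le d+1$, also preserving augmentations. In the same way define an equivariant chain homotopy $C_q(Y^{a}_\varepsilon)\to C_{q+1}(Y^{a_{q+1}}_\varepsilon)$, $q\le d$, between the inclusion and $\iota\gamma_\#$. At each stage one only has to fill a reduced $q$-cycle of $Y^{a_q}_\varepsilon$ in $Y^{a_{q+1}}_\varepsilon$.

Since $F_*$ is a resolution, $\gamma_\#\iota$ is homotopic to the identity in degrees at most $d$. Pass to coinvariants. Then $\gamma\iota_*$ is the identity of $H_d(BG)$, and $\iota_*\gamma$ is the map from level $a$ to level $b$. This proves the claim.

**Step 4.** *The limit.*

Consider a class in (10) that is killed by $\gamma$. Apply Step 3 to its components at level $a+1$. The class then maps to zero in $\check H_d(\tilde\Lambda^b_\rho/G)$ for some $b$.

Conversely, given a class in $H_d(BG)$, choose preimages in $H_d(Y^b_\varepsilon/G)$ for all small $\varepsilon$. For different $\varepsilon$ they differ by elements of $\ker\gamma$. By Step 3 they become compatible at a fixed higher level, where they define a Čech class.

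Hence $\varinjlim_a\check H_d(\tilde\Lambda^a_\rho/G)\cong H_d(BG)$. Now sum over $[\rho]$. The components of $C^0(M,B\Gamma)$ are the spaces $BZ(\rho)$, which gives the second isomorphism. The last assertion follows from Theorem A, since there are only countably many critical values. ∎

### 4.3 Proof of Theorem C

a) The first inequality holds for any complex of finite dimensional vector spaces, so it follows from Theorem A. For the second assertion, note that $\dim\mathrm{HM}^a_j$ is at most the number of critical points of index $j$, and apply Theorem B.

b) By the Poincaré inequality there is $a_0>0$ such that maps of Dirichlet energy at most $4a_0$ have mean value in $T$. Choose a regular $a\in[2a_0,3a_0]$. Then $\Lambda^a$ contains the constant maps, and the projected mean value retracts $\Lambda^a$ onto them. So $H_j(N)$ injects into $\mathrm{HM}^a_j$.

By Theorem B this subspace maps to zero in $\mathrm{HM}^b_j$ for a large regular $b$. This requires at least $\dim H_j(N)$ generators of index $j+1$ with action in $(a,b]$. Their Dirichlet energy is at least $a-a_0\ge a_0$.

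c) Consider maps into $\tilde N$, with the pulled back potential. Solutions project to solutions with values in $N$ and the same action.

Let $N$, hence $\tilde N$, be $n$-regular, and suppose that all critical points have action below some $a$. Proposition 3.4 shows that $\check H_*(\Lambda^a)\to\check H_*(\Lambda^b)$ is bijective for all $b>a$. By Theorem B, the compact space $\Lambda^a$ has the Čech homology of a point over every field. Over a field, Čech homology is dual to Čech cohomology, so the same holds for cohomology.

Choose a subgroup $\mathbb Z/p\subset\Gamma$. It acts freely on $\Lambda^a$. But by Smith's theorem [Br, III.7], an action of $\mathbb Z/p$ on a compact Hausdorff space that is Čech acyclic mod $p$ has a fixed point. This is a contradiction.

For the last assertion, let $V=0$ and use the following theorem of Karpukhin and Stern [KS, §2], with $W$ equal to half of their potential.

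> Suppose the target has no nonconstant stable harmonic 2-sphere. Then critical points of $\mathcal S_{\varepsilon_i}$, $\varepsilon_i\to0$, of bounded action and index subconverge strongly in $W^{1,2}$, with convergence of the actions, to a stationary harmonic map that is smooth off a closed set of dimension at most $n-3$.

If the energies of all such limits were below $a$, this theorem would replace Theorem 2.4 in the proof of Proposition 3.4 on every interval $[a,b]$. Theorem B needs no regularity for the simply connected target $\tilde N$. So the same contradiction results. ∎
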